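# Polynomial Hardness of Node-Disjoint Paths in Grids

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Node-Disjoint Paths problem (NDP) asks to connect as many given pairs of vertices as possible by vertex-disjoint paths in an undirected $N$-vertex graph. Chuzhoy, Kim and Nimavat showed that NDP is hard to approximate within almost polynomial factors, the largest being $N^{\Omega(1/(\log\log N)^2)}$.

We obtain a polynomial factor. Under the Exponential Time Hypothesis, there is a constant $c>0$ such that no polynomial-time algorithm approximates NDP within $N^c$, even in grids and in walls. The same holds for Edge-Disjoint Paths in walls. The reduction is deterministic and produces a single instance. Its main ingredient is a two-prover game in which a prover becomes bound to a permutation of $k$ items, although far fewer than $k\log k$ bits are exchanged.

## 1 Introduction

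An instance of Node-Disjoint Paths (NDP) consists of an undirected $N$-vertex graph and a set of *demand pairs* of its vertices, called *terminals*. A terminal may belong to several pairs. A solution routes some of the pairs by paths that share no vertex, and its value is the number of pairs routed. In Edge-Disjoint Paths (EDP), the paths need only avoid sharing edges. We write NDP-Grid for NDP on square grids.

Both problems are solvable in polynomial time for a fixed number of pairs [RS95], and both have $O(\sqrt N)$-approximation algorithms [KS04, CKS06]. For NDP in grids and EDP in walls, a ratio of $\tilde O(N^{1/4})$ is achievable [CK15].

Lower bounds have grown more slowly, from $\log^{1/2-\epsilon}N$ [ACG+10] to $2^{\Omega(\sqrt{\log N})}$ [CKN17]. To our knowledge, the strongest published ones are those of Chuzhoy, Kim and Nimavat [CKN18], which hold for NDP in grids and for both problems in walls. They rule out a factor of $2^{\log^{1-\epsilon}N}$ unless $\mathsf{NP}\subseteq\mathsf{RTIME}(n^{\mathrm{polylog}\,n})$, and a factor of $N^{\Omega(1/(\log\log N)^2)}$ if $\mathsf{NP}\not\subseteq\mathsf{RTIME}(2^{n^\delta})$ for some $\delta>0$. These bounds leave room for an $N^{o(1)}$-approximation, even in general undirected graphs.

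**Other Related Work.** Polynomial hardness is known in directed graphs [GKR+03]. In undirected graphs it must depend on exact disjointness, since EDP has a polylogarithmic approximation when each edge may carry two paths [CL16]. The proof in [CKN18] passes through a graph partitioning problem, whose basic version was later related to Densest $k$-Subgraph [CDGT23]. For the latter, Manurangsi [Man17] proved almost polynomial hardness under the Exponential Time Hypothesis (ETH).

**Our Results and Techniques.** We prove the following two theorems.

**Theorem 1.1.** *Assuming ETH, there is a constant $c>0$ such that NDP has no polynomial-time $N^c$-approximation algorithm, even on grid graphs or on wall graphs.*

**Theorem 1.2.** *Assuming ETH, there is a constant $c>0$ such that EDP has no polynomial-time $N^c$-approximation algorithm, even on wall graphs.*

Both follow from one unconditional reduction.

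**Theorem 1.3.** *For every constant $\kappa\ge1$ there are a constant $c>0$ and a deterministic algorithm with the following guarantee. Given a 3SAT formula $\varphi$ with $n$ clauses, for $n$ large enough, it constructs in time $2^{O(n/\log^\kappa n)}$ an $N$-vertex instance of NDP-Grid and an integer $R$, such that:*

- *if $\varphi$ is satisfiable, then $R$ pairs can be routed by node-disjoint paths inside the wall of the grid;*
- *otherwise, at most $R/N^c$ pairs can be routed by node-disjoint paths in the grid.*

ETH can therefore be replaced by the assumption that, for some $\kappa$, 3SAT has no algorithm with running time $2^{O(n/\log^\kappa n)}$. This is still a stronger time lower bound than those assumed in [CKN18]. We do not obtain polynomial hardness from $\mathsf P\ne\mathsf{NP}$, and the exponent $c$, which we do not compute, is very small.

We now outline the proof. We first show that routing in a grid can simulate a certain kind of two-prover game with a constant number of rounds. A game with $\nu$ bits of communication becomes a grid with $2^{O(\nu)}$ vertices. To get a polynomial gap, we need a game with $\nu=o(n)$ that remains sound when the provers succeed on only a $2^{-\epsilon\nu}$ fraction of the questions.

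We encode a satisfying assignment by $k=n/\mathrm{polylog}\,n$ polynomials over a field of size $q\approx(\log n)^{1/3}$. The first prover, Alice, evaluates them at random points. We would like the second prover, Bob, to supply their restrictions to random lines through these points, but this takes far more than the $O(k\log q)$ bits we can afford. However, there are only $k^{o(1)}$ possible restrictions, so Bob can send them *in sorted order*, as a short histogram.

The sorting permutation is never sent. Bob applies it to a random string $X$, obtaining a string $Y$. Alice applies it to a coloring that encodes her points and her answers. She is then shown $X$ or $Y$ on one color class at a time, and must supply the other string on that class. Submodularity of entropy and a dictatorship theorem show that the provers can succeed only if Alice's answers come from entries of the sorted list that Bob has already chosen.

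Several ingredients are borrowed.

- From [CKN18] we take the placement of terminals in segments of a row, the routing of all paths side by side, the use of separators to analyze a routing, and the passage from NDP to EDP in walls.
- Our initial constraint system bundles many proofs of proximity with a common query pattern. This idea comes from parameterized inapproximability [GLR+24]; see also [BKM25].
- Replacing an assignment by a histogram and a permutation appears in exact lower bounds for Subgraph Isomorphism [CFG+17].
- The arithmetization is standard [BS08], and conditioning on a few random coordinates is familiar from correlation rounding [RT12].

**Organization.** Section 2 collects the tools we use. Section 3 defines the games and constructs one for 3SAT, and Section 4 proves its soundness and Theorem 1.3. The reduction from games to grids is in Section 5, and Section 6 treats walls.

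## 2 Preliminaries

Logarithms are binary, and the degree of a polynomial is its total degree. We fix $\kappa$ throughout. Hidden constants may depend on it, and $n$ is assumed to be large.

**Grid and Wall Graphs.** A square grid of even side has vertices $(i,j)$, where $i$ is the column and $j$ is the row. Its *wall* keeps all horizontal edges, keeps the edge between $(i,j)$ and $(i,j+1)$ exactly when $i+j$ is even, and omits the resulting vertices of degree one. A wall has maximum degree three.

**The Block CSP Problem.** An instance consists of a multigraph $(V,E)$, an alphabet $\Sigma$, a block length $b$, and a relation $\mathcal R_{e,h,h'}\subseteq\Sigma^2$ for every $e\in E$ and $h,h'\in[b]$. An assignment gives each vertex $i$ a block $w_i\in\Sigma^b$. It satisfies the edge $e=(i,i')$ if $(w_i(h),w_{i'}(h'))\in\mathcal R_{e,h,h'}$ for all $h,h'$.

We derive the following theorem from short PCPs in Appendix A.

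**Theorem 2.1.** *There is a constant $\gamma>0$ such that a 3SAT formula $\varphi$ with $n$ clauses can be transformed in polynomial time into a Block CSP instance with these properties:*

- *the graph has no loops, and its degrees are between $1$ and $O(1)$;*
- *$|\Sigma|=O(1)$, $b\le\log^{O(1)}n$, and $\sqrt n\le|V|\le O(n/\log^{\kappa+1}n)$;*
- *if $\varphi$ is satisfiable, some assignment satisfies all edges, and otherwise every assignment violates at least $\gamma|E|$ edges.*

**Entropy.** All random variables take finitely many values. We say that $Z$ *determines* $X$ if $X$ is a function of $Z$. If $X$ ranges over a specified set $\mathcal X$, its *deficiency* given $Z$ is
$$\operatorname{def}(X\mid Z)=\log|\mathcal X|-H(X\mid Z).$$
Besides the chain rule and submodularity, we use four standard facts.

- **(E1)** If $X$ is a binary string and $Z$ determines a set $I$ of coordinates, then $H(X_I\mid Z)\ge\mathbf E|I|-\operatorname{def}(X\mid Z)$. The deficiencies of disjoint fixed substrings sum to at most that of $X$. Conditioning on a further variable $Z'$ raises the deficiency by at most $H(Z'\mid Z)$.
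- **(E2)** If $Z$ determines a subset of $\mathcal X$ of density at most $\beta$, then $X$ lies in it with probability at most $(\operatorname{def}(X\mid Z)+1)/\log(1/\beta)$.
- **(E3)** If $X,X'\in\mathcal X^k$ differ in $\eta k$ coordinates in expectation, then $H(X\mid X')\le k(h_2(\eta)+\eta\log|\mathcal X|)$, where $h_2$ is the binary entropy function.
- **(E4)** (Marton [Mar86]) A random $X\in\{0,1\}^K$ can be coupled with a uniform string so that their expected Hamming distance is at most $\sqrt{K\operatorname{def}(X)}$.

**Other Tools.** We rely on the following published results.

**Theorem 2.2** ([FKN02]). *If $F:\{0,1\}^K\to\{\pm1\}$ has Fourier weight at least $1-\eta$ on level one, then it agrees with a function $s\mapsto\pm(-1)^{s_i}$ on all but an $O(\eta)$ fraction of inputs.*

**Theorem 2.3** ([HKSS24], sharpening [AS03]). *There is an absolute constant $\tau\in(0,1]$ with the following property. Let $f:\mathbb F_q^m\to\mathbb F_q$, and assign to every line a univariate polynomial of degree at most $d$. Suppose that the polynomial of a random line agrees with $f$ at a random point of that line with probability at least $\epsilon$, where $\epsilon>\epsilon_0>(d/q)^\tau$. Then some polynomial of degree at most $d$ agrees with $f$ on at least an $\epsilon-\epsilon_0$ fraction of $\mathbb F_q^m$.*

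**Theorem 2.4** ([Mat14]). *If the intersection graph of a family of arcs in the plane has $M\ge2$ edges, then one can delete $O(\sqrt M\log M)$ vertices and split the rest into two mutually non-adjacent sets, each containing at most two thirds of all vertices.*

**Theorem 2.5** (Selberg; see [Lub94, Section 4.4]). *For primes $p$, the Cayley graphs of $\mathrm{SL}_2(\mathbb Z_p)$ with generators $\gamma_1=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\gamma_2=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ have edge expansion bounded below by a positive constant.*

## 3 Prefix Games

Our proxy problem is a game between Alice and Bob with rounds $0,\dots,L$, where $L$ is a constant. In round $j$, Alice receives a question $p_j$ and gives an answer $\alpha_j$, while Bob receives $p'_j$ and gives $\alpha'_j$. Each round also has a *label* $\xi_j$, which represents the information that becomes common to honest provers in that round.

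**Definition 1.** A *prefix game* fixes the lengths of the binary strings $p_j,\alpha_j,p'_j,\alpha'_j,\xi_j$, subject to
$$|\xi_0|=0,\qquad |\xi_j|\ge\max(|p_j|,|p'_j|)\ \text{ for }j\ge1,\qquad \sum_j|p_j|=\sum_j|p'_j|=\sum_j|\xi_j|.$$
It also specifies a set of *accepted* transcripts $(p_j,\alpha_j,p'_j,\alpha'_j)_{j\le L}$. Its *size* $\nu$ is the length of a transcript.

We write $\Delta_j=|p_{\le j}|-|\xi_{\le j}|$ and $\Delta'_j=|p'_{\le j}|-|\xi_{\le j}|$. These count the private bits of the two provers after round $j$. Both sequences are non-increasing.

**Definition 2.** A *perfect solution* is a set of accepted transcripts, each with a label $\xi=(\xi_0,\dots,\xi_L)$, within which the following hold.

1. Each of the strings $p$, $p'$ and $\xi$ takes every possible value exactly once.
2. The prefix $p_{\le j}$ determines $\alpha_j$ and $\xi_j$.
3. For $j\ge1$ and $i\le|p_j|$, the prefix $p_{<j}$ and the first $i$ bits of $p_j$ determine the first $i$ bits of $\xi_j$.
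4. Conditions 2 and 3 also hold for Bob.

A large routing will give us the following weaker object. One may think of $A_j$ and $B_j$ as the knowledge of the provers after round $j$, and of $C_j$ as knowledge they share.

**Definition 3.** An *entropic solution with slack $\zeta$* is a random accepted transcript, together with random variables $A_j,B_j,C_j$ for $0\le j\le L$, such that:

- **(P1)** $A_j$ determines $p_j,\alpha_j,C_j$ and all earlier $A_i$, and $B_j$ determines $p'_j,\alpha'_j,C_j$ and all earlier $B_i$;
- **(P2)** $\operatorname{def}(p_{j+1}\mid A_j)\le\zeta$ and $\operatorname{def}(p'_{j+1}\mid B_j)\le\zeta$ for $j<L$;
- **(P3)** $H(A_j\mid C_j)\le\Delta_j+\zeta$ and $H(B_j\mid C_j)\le\Delta'_j+\zeta$.

### 3.1 From 3SAT to Prefix Games

We start from the Block CSP instance given by Theorem 2.1.

**Polynomials.** Let $\mathbb F$ be a field whose size $q=\Theta((\log n)^{1/3})$ is a power of two, and put $d=\lfloor\sqrt q\rfloor$. Fix $\mathbb I\subseteq\mathbb F$ of size $\lfloor q^{1/4}\rfloor$ and a constant $m\ge2$ with $|\mathbb I|^m\ge b$. Pad the blocks, using trivial relations, so that their positions are indexed by $\mathbb I^m$. Regard $\Sigma$ as a subset of $\mathbb F$.

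Every relation $\mathcal R\subseteq\Sigma^2$ is the zero set in $\mathbb F^2$ of a polynomial of constant degree. To obtain one, take a binary quadratic form that vanishes only at the origin, and multiply its translates by the elements of $\mathcal R$. By interpolation, every edge $e$ therefore has a polynomial $\Phi_e(y,y',\alpha,\beta)$ of degree $O(q^{1/4})$ such that, for $y,y'\in\mathbb I^m$, it vanishes exactly when $(\alpha,\beta)\in\mathcal R_{e,y,y'}$.

For $j\le2m$, let $Z_j(y,y')=\prod_{\iota\in\mathbb I}((y,y')_j-\iota)$. For an edge $e=(i,i')$, consider the identity
$$\Phi_e\bigl(y,y',P_i(y),P_{i'}(y')\bigr)=\sum_{j=1}^{2m}Z_j(y,y')\,P_{e,j}(y,y').\tag{1}$$
If polynomials satisfy (1), then the restrictions of $P_i$ and $P_{i'}$ to $\mathbb I^m$ satisfy $e$. Conversely, given an assignment satisfying all edges, interpolate each block by a polynomial $P_i$. The left side of (1) then vanishes on $\mathbb I^{2m}$, and division by $Z_1,\dots,Z_{2m}$ gives the polynomials $P_{e,j}$. All degrees are $O(q^{1/4})\le d$.

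We call the indices $i\in V$ and $(e,j)\in E\times[2m]$ *slots*, and identify them with $[k]$. Thus $k=\Theta(|V|)$. Write $\partial u=\{i\}$ for the slot $u=i$, and $\partial u=\{i,i'\}$ for a slot of the edge $(i,i')$. Every vertex lies in $O(1)$ of these sets.

**Lines.** Every vertex $i$ will have a point $x_i\in\mathbb F^m$ and a slope $\sigma_i\in\mathbb F^{m-1}$. There are unique $t_i\in\mathbb F$ and $o_i\in\mathbb F^{m-1}$ such that the line $\ell_i(\cdot)$ given by $\ell_i(\theta)=(\theta,\sigma_i\theta+o_i)$ satisfies $\ell_i(t_i)=x_i$.

We record all the lines as the string $\ell=(\sigma,o)$, with the slopes first. The correspondence between $(x,\sigma)$ and $(\ell,t)$ is a bijection. Put $t[u]=(t_i,t_i)$ for the slot $u=i$, and $t[u]=(t_i,t_{i'})$ for a slot of the edge $(i,i')$.

**Colorings.** Choose a group $\Gamma=\mathrm{SL}_2(\mathbb Z_p)$ with $100\log q\le|\Gamma|=O(\log q)$. Fix a map $\mathrm{Enc}:\mathbb F\to\{0,1\}^\Gamma$ such that, for all $\alpha\ne\beta$ and all $\delta\in\Gamma$,
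$$\mathrm{Enc}(\alpha)_g\ne\mathrm{Enc}(\beta)_{g\delta}\quad\text{for at least }|\Gamma|/4\text{ elements }g\in\Gamma.\tag{2}$$
A random map fails with probability at most $q^2|\Gamma|\exp(-|\Gamma|/8)<1$, and exhaustive search finds a suitable map in time polynomial in $n$.

Let $\Theta=[k]\times\Gamma$ and $K=|\Theta|$, so $K$ has order $k\log q$. For $h=1,2$, let $E_h$ be the permutation $(u,g)\mapsto(u,\gamma_hg)$ of $\Theta$. Given $r\in\{0,1\}^\Theta$ and $z\in(\mathbb F^3)^k$, the coloring $\mathrm{col}(r,z)$ gives $y=(u,g)$ the color
$$\bigl(r(y),\ r(E_1y),\ r(E_2y),\ \mathrm{Enc}(z_{u,1})_g,\ \mathrm{Enc}(z_{u,2})_g,\ \mathrm{Enc}(z_{u,3})_g\bigr).$$
Number the colors $1,\dots,64$ so that those whose first bit is $1$ come first.

**The Game.** The game $\mathcal G(\varphi)$ has $L=66$, with the following rounds.

| Round | Alice receives | Alice answers | Bob receives | Bob answers | Label |
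|---|---|---|---|---|---|
| $0$ | $x,r$ | $a$ | $X$ | | |
| $1$ | $\sigma$ | $r',z$ | $\ell$ | $Y,(F_w)_{w\le k}$ | $\ell$ |
| $2$ | $M_1$ | $X^{(1)},Y^{(1)}$ | $t,r,D_1$ | | $t,r,M_1$ |
| $j+1$, for $2\le j\le64$ | $M_j$ | $X^{(j)},Y^{(j)}$ | $D_j$ | | $M_j$ |
| $66$ | $M_{65}$ | | | | $M_{65}$ |

Here $a\in\mathbb F^k$ and $z\in(\mathbb F^3)^k$. The strings $r,r',X,Y,M_j,D_j,X^{(j)},Y^{(j)}$ lie in $\{0,1\}^\Theta$.

The sequence $F_1,\dots,F_k$ consists of bivariate polynomials of degree at most $d$, sorted according to a fixed order. It is encoded by the multiplicity of each polynomial, which takes $q^{q^2}\lceil\log(k+1)\rceil=n^{o(1)}\le K$ bits at most. Hence
$$K\le\nu=O(K)=O(n/\log^\kappa n).$$

Given a transcript, put $z'_u=(t[u],a_u)$. Let $I_j$ and $J_j$ be the classes of color $j$ in $\mathrm{col}(r,z)$ and $\mathrm{col}(r',z')$, respectively. The transcript is accepted if all of the following hold.

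- **(A1)** The pair $(\ell,t)$ corresponds to $(x,\sigma)$, and the two copies of $r$ are equal.
- **(A2)** Every edge $e=(i,i')$ satisfies $\Phi_e(x_i,x_{i'},a_i,a_{i'})=\sum_jZ_j(x_i,x_{i'})\,a_{e,j}$.
- **(A3)** Every $w\in[k]$ satisfies $z_{w,3}=F_w(z_{w,1},z_{w,2})$.
- **(A4)** Every color $j$ satisfies $|I_j|=|J_j|$.
- **(A5)** For $j\le32$, $M_j$ is obtained from $D_j$ by overwriting the positions in $J_j$ with $Y_{J_j}$. For $32<j\le64$, it is obtained by overwriting the positions in $I_j$ with $X_{I_j}$. The string $M_{65}$ lists, in order, the $K$ original bits of the strings $D_j$ that were overwritten.
- **(A6)** The string $X^{(j)}$ agrees with $X$ on $I_j$, and $Y^{(j)}$ agrees with $Y$ on $J_j$. Both are zero elsewhere.

The strings $D_j$ serve only to give the messages fixed lengths. The accepted transcripts can be listed in time $2^{O(K)}$.

**Claim 3.1.** *If $\varphi$ is satisfiable, then $\mathcal G(\varphi)$ has a perfect solution.*

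*Proof.* Fix polynomials $P_u$ of degree at most $d$ satisfying (1), and let $a_u=P_u(x_{\partial u})$. For a given $\ell$, define $G_u(\theta,\theta')$ to be $P_i(\ell_i(\theta))$ if $u=i$, and $P_u(\ell_i(\theta),\ell_{i'}(\theta'))$ if $u$ is a slot of the edge $(i,i')$.

Let $\rho$ be a permutation of $[k]$, depending only on $\ell$, such that the list defined by $F_{\rho(u)}=G_u$ is sorted. Put
$$\pi(u,g)=(\rho(u),g),\qquad Y=X\circ\pi,\qquad r'=r\circ\pi,\qquad z_{\rho(u)}=z'_u.$$
Since $\pi$ commutes with $E_1$ and $E_2$, it maps $J_j$ onto $I_j$. For each choice of $x,\sigma,r,X,D_1,\dots,D_{64}$, conditions (A5) and (A6) now complete an accepted transcript.

Each of $p$, $p'$ and $\xi$ determines this choice and has the same length. This proves condition 1 of Definition 2.

After round 1, Alice knows $\ell,t,r$ and $\pi$. She can therefore compute each of $X_{I_j},Y_{J_j}$ from the other. Her question $\sigma$ is a prefix of $\xi_1$, and all later label bits are either known to her already or received in order.

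Bob receives $\ell,t,r$ in the order in which they occur in the labels. From then on he knows both colorings and both $X$ and $Y$, so he obtains each bit of $M_j$ from the corresponding bit of $D_j$. Finally, he knows $M_{65}$. This proves the remaining conditions. ∎

### 3.2 From Prefix Games to NDP

The next theorem is proved in Section 5.

**Theorem 3.2.** *Fix $L$. Given the accepted transcripts of a prefix game of sufficiently large size $\nu$, one can deterministically construct, in time $2^{O(\nu)}$, an instance of NDP-Grid and an integer $R$ such that:*

- *if the game has a perfect solution, then $R$ pairs can be routed by node-disjoint paths inside the wall;*
- *if $R/2^{\zeta}$ pairs can be routed by node-disjoint paths in the grid, where $0\le\zeta\le\nu$, then the game has an entropic solution with slack $3\zeta+O(\log\nu)$.*

## 4 The Hardness Proof

The remaining ingredient is the soundness of the game.

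**Theorem 4.1.** *There is a constant $0<\epsilon\le1$ such that, for all large $n$, if $\varphi$ is unsatisfiable then $\mathcal G(\varphi)$ has no entropic solution with slack $\epsilon K$.*

*Proof of Theorem 1.3.* Apply Theorem 3.2 to $\mathcal G(\varphi)$. The running time and $N$ are $2^{O(K)}$. The satisfiable case follows from Claim 3.1.

In the unsatisfiable case, routing $R/2^{\epsilon K/4}$ pairs would give an entropic solution with slack $3\epsilon K/4+O(\log K)\le\epsilon K$, contrary to Theorem 4.1. Finally, $2^{\epsilon K/4}\ge N^c$ for a constant $c>0$. ∎

Suppose now that Theorem 4.1 is false. Then there is a sequence of unsatisfiable formulas, with $n\to\infty$, whose games have entropic solutions with slack $o(K)$. **All asymptotic statements in this section refer to this sequence.**

Write $A,B,C$ for $A_1,B_1,C_1$. Property (P2) gives
$$\operatorname{def}(\sigma\mid A_0)=o(K),\qquad\operatorname{def}(\ell\mid B_0)=o(K),\qquad\operatorname{def}(t,r\mid B)=o(K).\tag{3}$$
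The last two bounds and the chain rule give
$$\operatorname{def}(x,\sigma,r\mid C_0)=\operatorname{def}(\ell,t,r\mid C_0)=o(K).\tag{4}$$
Measuring lengths in bits, we have $\Delta_0=|x|+|r|$, $\Delta_1=|t|+|r|$ and $\Delta'_1=K$. Combining (P3) with (3) and (4), we obtain
$$H(a\mid x,r,C_0)=o(K),\qquad H(A\mid t,r,C)=o(K),\qquad H(B\mid C)\le K+o(K).\tag{5}$$

We prove the following two lemmas in turn. The second contradicts Theorem 2.1, and so establishes Theorem 4.1.

**Lemma 4.2.** *The variable $B$ determines bivariate polynomials $G_1,\dots,G_k$ of degree at most $d$ such that the expected number of slots with $a_u\ne G_u(t[u])$ is $o(k)$.*

**Lemma 4.3.** *Some assignment to the Block CSP instance violates only $o(|E|)$ edges.*

### 4.1 Proof of Lemma 4.2

A *cut* is a pair $Q=(I,J)$ of subsets of $\Theta$. We write $|Q|=|I|+|J|$ and $W_Q=(X_I,Y_J)$, and take unions and intersections of cuts componentwise.

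The *initial cuts* are $Q_j=(I_1\cup\dots\cup I_j,\ J_1\cup\dots\cup J_j)$. They are determined by $A$. The two sides of $Q_{32}$ are the supports of $r$ and $r'$, which we denote by $I^*$ and $J^*$.

**Step 1 [What the last rounds guarantee].** We show that
$$H(W_{Q_j}\mid A)\le\tfrac12\mathbf E|Q_j|+o(K)\quad\text{for every }j,\tag{6}$$
$$H(X_{I^*}\mid Y_{J^*},A)=o(K),\tag{7}$$
$$H(X\mid X_{I^*},A)\ge K-\mathbf E|I^*|-o(K).\tag{8}$$

Let $S_j$ be the string that (A5) writes into $M_j$. By (A6), the variable $A_j$ determines $A$ and $W_{Q_{j-1}}$. Applying (P2) to $p_{j+1}=M_j$, and then (E1), gives
$$H(S_j\mid W_{Q_{j-1}},A)\ge\mathbf E|I_j|-o(K).\tag{9}$$
On the other hand, $H(X,Y\mid A)\le H(B\mid C)\le K+o(K)$. Subtracting the contributions (9) of the colors after $j$ proves (6).

Summing (9) over $j\le32$ gives $H(Y_{J^*}\mid A)\ge\mathbf E|J^*|-o(K)$, which together with (6) proves (7). Summing (9) over $j>32$ proves (8).

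**Step 2 [Running Alice several times against the same Bob].** Apply (E4) to the law of $r$ given each value of $B$. By (3) and concavity, we can adjoin a string $s\in\{0,1\}^\Theta$ such that:

- $s$ is uniform and independent of $B$;
- $s$ is conditionally independent of $A$ given $(B,r)$;
- the expected Hamming distance between $r$ and $s$ is $o(K)$.

By (E3) and (5),
$$H(A\mid C,s)\le H(r\mid s)+|t|+H(A\mid t,r,C)\le|t|+o(K).$$
By (3), we also have $H(A\mid B,s)\ge H(t\mid B,r)\ge|t|-o(K)$. Thus
$$H(A\mid C,s)-H(A\mid B,s)=o(K).\tag{10}$$

A *probe* is an experiment of the following form.

1. Draw $(A,s,B)$.
2. Using only $(A,s)$ and fresh randomness, draw strings $s^1,s^2$. Each must be uniform given $(A,s)$, but they may be correlated with one another.
3. Independently for $h=1,2$, draw $A^h$ from the conditional law of $A$ given the current value of $B$ and the value $s^h$ of $s$.

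Each $(A^h,s^h,B)$ has the same law as $(A,s,B)$. Denote the cut $(I^*,J^*)$ of $A^h$ by $(I^h,J^h)$. The set $I^h$ differs from the support of $s^h$ in $o(K)$ elements in expectation.

The *record* of the probe is $\Omega=(A,s,s^1,s^2,A^1,A^2)$. We claim that it reveals little about $B$:
$$I(\Omega;B\mid C)=o(K).\tag{11}$$
Expand this mutual information by the chain rule. The contribution of $(A,s)$ is the left side of (10), and that of $(s^1,s^2)$ is zero. The contribution of $A^h$ is at most $H(A^h\mid C,s^h)-H(A^h\mid B,s^h)$, which is again the left side of (10).

**Step 3 [Both of Bob's strings are almost uniform].** Take the probe in which $s^1$ is a fresh uniform string and $s^2$ is its complement. Up to $o(K)$ elements in expectation, $I^1$ and $I^2$ are complementary sets of size $K/2$.

By (11), replacing $A^h$ by $\Omega$ in the conditioning of (8) costs only $o(K)$. Therefore $H(X\mid X_{I^h},\Omega)\ge K/2-o(K)$ for both values of $h$. The case $h=2$ implies $H(X_{I^1}\mid\Omega)\ge K/2-o(K)$. Adding the case $h=1$ gives $H(X\mid\Omega)\ge K-o(K)$.

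Applying (7) to both $A^1$ and $A^2$ gives $H(X\mid Y,\Omega)=o(K)$, so $H(Y\mid\Omega)\ge K-o(K)$ as well. In particular, $X$ and $Y$ have deficiency $o(K)$ given $C$. By (11), it follows that *in every probe*
$$\operatorname{def}(X\mid\Omega)=o(K),\qquad\operatorname{def}(Y\mid\Omega)=o(K).\tag{12}$$

**Step 4 [Tight cuts].** Fix a probe. A cut $Q=(I,J)$ determined by $\Omega$ is *tight* if $H(W_Q\mid\Omega)\le\frac12\mathbf E|Q|+o(K)$. By (6), the initial cuts of $A$, $A^1$ and $A^2$ are tight.

By (12) and (E1), every cut determined by $\Omega$ satisfies
$$H(W_Q\mid\Omega)\ge\max(\mathbf E|I|,\mathbf E|J|)-o(K).\tag{13}$$
Hence a tight cut is *balanced*, meaning that $\mathbf E|I|=\mathbf E|J|+o(K)$.

Moreover, unions and intersections of tight cuts are tight. Indeed, if $Q$ and $Q'$ are tight, then submodularity gives
$$H(W_{Q\cup Q'}\mid\Omega)+H(W_{Q\cap Q'}\mid\Omega)\le\tfrac12\mathbf E|Q\cup Q'|+\tfrac12\mathbf E|Q\cap Q'|+o(K).$$
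By (13), neither entropy can be smaller than its corresponding term on the right by more than $o(K)$, so both cuts are tight.

**Step 5 [Each bit of $r'$ follows one bit of $s$].** Take the probe in which $s^1$ is a fresh uniform string, and $s^2$ is obtained by flipping each of its bits independently with probability $3/4$. The union and the intersection of $(I^1,J^1)$ and $(I^2,J^2)$ are balanced, so
$$\mathbf E|J^1\triangle J^2|=\mathbf E|I^1\triangle I^2|+o(K)=\tfrac34K+o(K).\tag{14}$$

For each value of $B$ and each $y\in\Theta$, define $f_{B,y}(s)=\mathbf E[(-1)^{r'(y)}\mid B,s]\in[-1,1]$. By (14), the average of $f_{B,y}(s^1)f_{B,y}(s^2)$ over $B,y,s^1,s^2$ is $-\frac12+o(1)$.

If $f_{B,y}$ has Fourier weight $w_j$ on level $j$, then its contribution to this average is
$$\sum_j(-\tfrac12)^jw_j\ge-\tfrac12w_1-\tfrac18(1-w_1).$$
So $w_1=1-o(1)$ on average.

A function into $[-1,1]$ with $w_1=1-\eta$ is within $L^2$-distance $\sqrt\eta$ of its sign, and the sign has level-one weight at least $1-4\eta$. We can therefore apply Theorem 2.2. It gives a map $\pi:\Theta\to\Theta$ and a string $\beta\in\{0,1\}^\Theta$, both determined by $B$, such that
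$$\mathbf E\,\bigl|\{y:r'(y)\ne s(\pi y)\oplus\beta(y)\}\bigr|=o(K).\tag{15}$$

**Step 6 [The same map carries the whole coloring].** Let $(I,J)$ be an initial cut of $A$. Define $\hat I$ in the same way as $I$, but from the coloring $\mathrm{col}(s,z)$. Each bit of $r$ affects at most three colors, so $\mathbf E|I\triangle\hat I|=o(K)$. We show that $J$ is close to $\pi^{-1}(\hat I)$.

In any probe, (15) shows that $J^1\cap J^2$ differs in $o(K)$ elements, in expectation, from
$$\tilde J=\{y:s^1(\pi y)=s^2(\pi y)=1\oplus\beta(y)\}.$$

First let $s^1$ be a fresh uniform string, and let $s^2$ agree with it on $\hat I$ and disagree with it elsewhere. Then $\mathbf E|(I^1\cap I^2)\setminus I|=o(K)$. Both $(I,J)$ and its union with $(I^1\cap I^2,J^1\cap J^2)$ are balanced, so $\mathbf E|\tilde J\setminus J|=o(K)$. Given $(A,s,B)$, each element of $\pi^{-1}(\hat I)$ belongs to $\tilde J$ with probability $1/2$. Hence $\mathbf E|\pi^{-1}(\hat I)\setminus J|=o(K)$.

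Next let $s^2$ disagree with $s^1$ on $\hat I$ and agree with it elsewhere. Now $\mathbf E|I\cap I^1\cap I^2|=o(K)$, so balance gives $\mathbf E|J\cap\tilde J|=o(K)$. Each element outside $\pi^{-1}(\hat I)$ belongs to $\tilde J$ with conditional probability $1/2$. Hence $\mathbf E|J\setminus\pi^{-1}(\hat I)|=o(K)$.

Applying this to all 64 initial cuts, we conclude that
$$\mathbf E\,\bigl|\{y:\mathrm{col}(r',z')(y)\ne\mathrm{col}(s,z)(\pi y)\}\bigr|=o(K).\tag{16}$$

**Step 7 [The map moves whole slots].** Fix $h\in\{1,2\}$. Apply (16) to the first bit of the color of $E_hy$, and to bit $h+1$ of the color of $y$. In expectation, all but $o(K)$ coordinates $y$ satisfy
$$s(\pi E_hy)=r'(E_hy)=s(E_h\pi y).$$
The string $s$ is uniform and independent of $\pi$. Whenever $\pi E_hy\ne E_h\pi y$, the two outer terms therefore differ with probability $1/2$. So the expected number of coordinates with $\pi E_hy\ne E_h\pi y$ is $o(K)$.

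For a slot $u$, write $\pi(u,g)=(w_u(g),\,g\,\delta_u(g))$. The equality $\pi E_h(u,g)=E_h\pi(u,g)$ says that $(w_u,\delta_u)$ takes the same value at $g$ and at $\gamma_hg$.

By Theorem 2.5, a function on $\Gamma$ that changes along $M$ edges of the Cayley graph is constant outside $O(M)$ elements. To see this, apply expansion to each of its level sets other than the largest. Let $(\rho(u),\delta(u))$ be the most frequent value of $(w_u,\delta_u)$; it is determined by $B$. Then $\pi(u,g)=(\rho(u),g\delta(u))$ for all but $o(K)$ coordinates in expectation.

Now use the last three bits of the colors in (16). In expectation, all but $o(k)$ slots $u$ have the property that, for $j=1,2,3$,
$$\mathrm{Enc}(z'_{u,j})_g=\mathrm{Enc}(z_{\rho(u),j})_{g\delta(u)}\quad\text{for more than }\tfrac34|\Gamma|\text{ elements }g.$$
For such a slot, (2) forces $z'_u=z_{\rho(u)}$. Condition (A3) then gives $a_u=F_{\rho(u)}(t[u])$. Taking $G_u=F_{\rho(u)}$ proves the lemma. ∎

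### 4.2 Proof of Lemma 4.3

We use two auxiliary lemmas, both proved in Appendix B. The first expresses the expansion of a product of point-line incidence graphs.

**Lemma 4.4.** *Let $x\in(\mathbb F^m)^v$ and $\sigma\in(\mathbb F^{m-1})^v$ be random, and let $(\ell,t)$ correspond to $(x,\sigma)$. For every random variable $Z$,*
$$\operatorname{def}(x\mid Z)\le m\bigl(\operatorname{def}(\sigma\mid x,Z)+\operatorname{def}(t\mid\ell,Z)+v\bigr).$$

The second is a list-decoding form of Theorem 2.3. Put $\lambda=q^{c_0}$, where $c_0=\min\{\tau/10,\ 1/(100m)\}$.

**Lemma 4.5.** *Let $h\in\{1,2\}$, and let $T$ assign at most $\lambda$ field elements to each point of $\mathbb F^{hm}$. There is a list $\mathcal L$ of at most $2\lambda^5$ polynomials of degree at most $d$ with the following property. Put $T'(y)=T(y)\setminus\{P(y):P\in\mathcal L\}$. Call a tuple of lines $(\ell_1,\dots,\ell_h)$* clean *if every $h$-variate polynomial $G$ of degree at most $d$ satisfies*
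$$\Pr_{\theta\in\mathbb F^h}\bigl[G(\theta)\in T'(\ell_1(\theta_1),\dots,\ell_h(\theta_h))\bigr]<1/\lambda.$$
*Then all but a $1/\lambda$ fraction of the tuples are clean.*

Let $Z_0=(C_0,r)$. For a set $U$ of slots, write $\partial U=\bigcup_{u\in U}\partial u$.

**Step 1 [A set of answers depends only on its own points].** We show that there is $\eta=o(1)$, which we may take to be positive, such that every fixed set $U$ satisfies
$$H(a_U\mid x_{\partial U},Z_0)\le\eta K.\tag{17}$$

By Lemma 4.2 and (E3), $H(a_U\mid B,t_{\partial U})=o(K)$, uniformly in $U$. Let $\bar x,\bar\sigma,\bar\ell,\bar t$ denote the coordinates outside $\partial U$, and put $Z'=(Z_0,x_{\partial U},a_U)$.

Since $A_0$ determines $(\bar x,Z')$, we have $\operatorname{def}(\bar\sigma\mid\bar x,Z')=o(K)$ by (3). Since $(B,r,t_{\partial U},a_U)$ determines $(\bar\ell,Z')$, we also have
$$\operatorname{def}(\bar t\mid\bar\ell,Z')\le\operatorname{def}(\bar t\mid B,r,t_{\partial U})+H(a_U\mid B,t_{\partial U})=o(K).$$
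Lemma 4.4 now gives $\operatorname{def}(\bar x\mid Z')=o(K)$, because $|V|=o(K)$. Together with (5), this proves (17):
$$H(a_U\mid x_{\partial U},Z_0)=I(a_U;\bar x\mid x_{\partial U},Z_0)+H(a_U\mid x,Z_0)\le\operatorname{def}(\bar x\mid Z')+o(K).$$

**Step 2 [Passing to single slots].** Put $O_u=(x_{\partial u},a_u)$, and let $\bar b$ be the average length of $x_{\partial u}$ in bits. Draw independent uniform slots $u_1,u_2,\dots$.

The quantity $H(O_{u_j}\mid Z_0,O_{u_1},\dots,O_{u_{j-1}})$, averaged over these slots, is non-increasing in $j$. By (17), its sum over $j\le M:=\lceil\sqrt\eta\,k\rceil$ is at most $M\bar b+\eta K$. Consequently there is a fixed set $U$ of fewer than $M=o(k)$ slots such that $Z=(Z_0,(O_u)_{u\in U})$ satisfies
$$\frac1k\sum_uH(O_u\mid Z)\le\bar b+\frac{\eta K}{M}=\bar b+o(\log q).\tag{18}$$

The variables added to $Z_0$ contain only $o(K)$ bits. Thus (3), (4) and (E1) show that $\operatorname{def}(x\mid Z)$, $\operatorname{def}(\ell\mid Z)$ and $\operatorname{def}(t\mid B,Z)$ are $o(K)$.

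The slots can be split into $O(1)$ classes within which the sets $\partial u$ are disjoint. By (E1), the first three of the following quantities are therefore $o(\log q)$ on average over $u$. By (18), so is the fourth:
$$\operatorname{def}(x_{\partial u}\mid Z),\qquad\operatorname{def}(\ell_{\partial u}\mid Z),\qquad\operatorname{def}(t_{\partial u}\mid B,Z),\qquad H(a_u\mid x_{\partial u},Z).\tag{19}$$

**Step 3 [Decoding].** For each slot and each value of $Z$, let $T_u(y)$ consist of the values that $a_u$ takes with probability at least $1/\lambda$ given $Z$ and $x_{\partial u}=y$. If this conditioning has probability zero, the set is empty. Apply Lemma 4.5 to obtain $\mathcal L_u$ and $T'_u$, both determined by $Z$.

On average over $u$, each of the following events has probability $o(1)$.

1. $a_u\notin T_u(x_{\partial u})$. By Markov's inequality, its probability is at most $H(a_u\mid x_{\partial u},Z)/\log\lambda$.
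2. The tuple $\ell_{\partial u}$ is not clean. This follows from (E2) and (19).
3. The tuple $\ell_{\partial u}$ is clean and $G_u(t[u])\in T'_u(x_{\partial u})$. Given $(B,Z)$, this confines $t_{\partial u}$ to a set of density less than $1/\lambda$, so (E2) and (19) apply again.
4. $a_u\ne G_u(t[u])$. This is Lemma 4.2.

If none of these events occurs, some $P_u\in\mathcal L_u$ satisfies $P_u(x_{\partial u})=a_u$. Choose the first such polynomial.

Now fix an edge $e=(i,i')$ and a value of $Z$. There are at most $(2\lambda^5)^{2m+2}$ ways to choose polynomials from the lists of the slots occurring in (1). For each choice that violates (1), the two sides agree on an $O(d/q)$ fraction of $\mathbb F^{2m}$. The union of these agreement sets has density at most $q^{-1/4}$, by the choice of $c_0$. By (E2) and (19), the point $(x_i,x_{i'})$ lies in this union with probability $o(1)$, on average over $e$.

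Suppose that all the polynomials for $e$ have been chosen and that this point is outside the union. Then (A2) implies that they satisfy (1).

Assign to each vertex $i$ the restriction of $P_i$ to $\mathbb I^m$. Use an arbitrary block if $P_i$ is undefined or if this restriction takes a value outside $\Sigma$. The resulting random assignment violates $o(|E|)$ edges in expectation, which proves the lemma. ∎

## 5 From Prefix Games to NDP-Grid

This section proves Theorem 3.2.

### 5.1 The Construction

Every terminal will have a binary *address*. A source address contains Alice's questions and masked versions of her answers, and a destination address contains the same for Bob. The masks allow a perfect solution to use every terminal.

**Addresses.** Let $\mu=10\nu$. Identify the field $\mathbb K=\mathbb F_{2^\mu}$ with $\{0,1\}^\mu$ so that addition is bitwise, and regard answers as elements of $\mathbb K$ by padding with zeros.

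For an accepted transcript, elements $z,z'\in\mathbb K$, and masks $c_0,\dots,c_L\in\mathbb K^4$, put
$$U_j=c_j+(\alpha_j,\,z\alpha_j,\,0,\,0),\qquad U'_j=c_j+(0,\,0,\,\alpha'_j,\,z'\alpha'_j).$$
Each such choice gives one demand pair, with the addresses shown below. If the transcript belongs to a perfect solution, the pair also has an *extended label*.

| Source address | $z,p_0$ | $U_0$ | $p_1$ | $U_1$ | $\cdots$ | $p_L$ | $U_L$ | $z'$ |
|---|---|---|---|---|---|---|---|---|
| **Destination address** | $z',p'_0$ | $U'_0$ | $p'_1$ | $U'_1$ | $\cdots$ | $p'_L$ | $U'_L$ | $z$ |
| **Extended label** | (empty) | $c_0$ | $\xi_1$ | $c_1$ | $\cdots$ | $\xi_L$ | $c_L$ | $z,z'$ |

The three strings have the same length $\Lambda=\Theta(\nu)$, and we set $R=2^\Lambda$. A demand pair determines its transcript, since $U_j-U'_j$ contains both answers.

We call the entries of the table *segments*. For $0\le i<\Lambda$, define $\psi(i)$ as follows. If bit $i+1$ of a source address lies in its first segment, then $\psi(i)=0$. Otherwise, suppose this bit has $i'$ predecessors in its segment. Then $\psi(i)$ is $i'$ plus the total length of the label segments in earlier columns. Define $\psi'$ in the same way for destinations. By Definition 1, $i-\psi(i)$ and $i-\psi'(i)$ are non-increasing after the first segment.

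**Locations of the terminals.** Take a square grid of side $16\cdot4^\Lambda$. Place all $2^\Lambda$ sources on a middle row, in lexicographic order. Two consecutive sources whose longest common prefix has length $i$ are placed at distance $4\cdot2^{\Lambda-\psi(i)}$.

After a further distance of $4\cdot2^\Lambda$, place all destinations in the same manner, using $\psi'$. The entire arrangement has length at most $12\cdot4^\Lambda$, and we center it in the row. The construction takes time $2^{O(\nu)}$.

**Boxes.** Let $\Lambda_j$ be the length of the extended label through $c_j$. The *level-$j$ prefix* of an address ends with $U_j$ or $U'_j$. Its length is $\Lambda_j+\Delta_j+\mu$ for a source, and $\Lambda_j+\Delta'_j+\mu$ for a destination.

A *level-$j$ box* is the shortest subpath of the row containing all sources, or all destinations, with a given level-$j$ prefix. Distinct boxes of the same level are disjoint. With $i_0=\Lambda_j+\Delta_j+\mu$, a source box has length
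$$\sum_{i=i_0}^{\Lambda-1}2^{i-i_0}\cdot4\cdot2^{\Lambda-\psi(i)}\le4\Lambda\,2^{\Lambda-\Lambda_j},\tag{20}$$
because $i-\psi(i)\le\Delta_j+\mu$ for $i\ge i_0$. The same bound holds for destination boxes.

### 5.2 From Perfect Solutions to Routing

Take all demand pairs whose transcripts belong to a perfect solution. By Definition 2, there are $2^\Lambda$ of them, and they use every terminal and every extended label exactly once.

Within this set, the first $i$ bits of the source address determine the first $\psi(i)$ bits of the extended label. For the question segments this is Definition 2. For $U_j$, it holds because the earlier segments determine $U_j-c_j$. For the final segment it is immediate. The same argument applies to destinations, with $\psi'$.

Read each extended label as an integer, and write $\xi(v)$ for the label of the pair using the terminal $v$. It follows that consecutive terminals $v,v'$ on the row are at distance at least
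$$4\bigl(|\xi(v)-\xi(v')|+1\bigr).$$

We construct a path $P$ in the wall that runs from left to right and passes through the point $2\xi(v)$ rows below each terminal $v$. Between two consecutive such points, it repeatedly takes one step to the right, followed by one vertical step toward the target row if that step is needed and available. The required vertical edge is available in at least every second column. There are at least $4|\xi(v)-\xi(v')|+3$ intermediate columns, which suffices for the $2|\xi(v)-\xi(v')|$ vertical steps.

The path $P$ meets each column in at most two vertices, and these are consecutive. Its vertical translates by distinct even amounts are therefore disjoint. They lie in the wall, since even translations preserve its pattern and we stay far from the boundary.

The translate by $2\xi$ rows upward contains both terminals with label $\xi$. Taking the subpath between them, for every $\xi$, routes $R$ pairs.

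### 5.3 From Routing to Entropic Solutions

Suppose that a set $S_0$ of at least $2^{\Lambda-\zeta}$ pairs is routed by node-disjoint paths in the grid. These pairs have distinct terminals.

For a set of pairs, form the graph whose vertices are the level-$j$ boxes, with one edge for each pair. The edge sets of its connected components are the *level-$j$ clusters*.

**Step 1 [Making the clusters small].** We find $S_1\subseteq S_0$ with $|S_1|\ge|S_0|/2$ in which every level-$j$ cluster has at most $\Lambda^72^{\Lambda-\Lambda_j}$ pairs, for every $j$.

Fix $j$. By (20), a box has at most $h=5\Lambda2^{\Lambda-\Lambda_j}$ vertices. For each pair, choose an arc joining the left ends of its two boxes, inside the union of these boxes and its routing path. Pairs that share a box have intersecting arcs.

If two arcs intersect, then the routing path of one pair meets a box of the other. A box meets at most $h$ routing paths. Thus any $M$ of the arcs form at most $2hM$ intersecting pairs.

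As long as a family has $M>\Lambda^5h$ arcs, split it using Theorem 2.4; families with fewer than two intersecting pairs are split trivially. This discards $O(\Lambda\sqrt{hM})=O(M/\Lambda^{3/2})$ arcs. The recursion has depth $O(\Lambda)$, so it discards $O(|S_0|/\sqrt\Lambda)$ pairs in total.

Every remaining cluster lies within one final family, whose size is at most $\Lambda^5h\le\Lambda^72^{\Lambda-\Lambda_j}$. Doing this at all $L+1$ levels gives $S_1$.

From now on, $\bar A_j$, $\bar B_j$ and $\bar C_j$ denote the level-$j$ source prefix, destination prefix and cluster in $S_1$ of a pair. Each of the two prefixes determines the cluster.

**Step 2 [Making the boxes well populated].** Put $\theta=2^{-\zeta}/(8L+8)$. While some box has a positive fraction, but less than a $\theta$ fraction, of its terminals in use, delete the pairs using it.

The boxes of one level on one side account for at most $\theta2^\Lambda$ deletions. The remaining set $S_2$ therefore has at least $2^{\Lambda-\zeta}/4$ pairs.

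**Step 3 [Recovering the answers from the prefixes].** Fix $j$, and draw a uniform pair from $S_2$. We have three bounds.

- Given $\bar A_j$, each value of $z'$ has probability at most $2^{-\mu}/\theta$, because $z'$ is a later segment of the source address. The same bound holds for each value of $\bar B_j$, which contains $z'$.
- Given $\bar B_j$, each value of $z$ has probability at most $2^{-\mu}/\theta$.
- The remaining pairs of a cluster use at most $\Lambda^72^{\Delta'_j+\mu}/\theta$ values of $\bar B_j$, by Steps 1 and 2.

Draw a second uniform pair with the same $\bar A_j$. If the two pairs have different answers $\alpha_j$, then their segments $U'_j$ differ by a vector beginning with $(\delta,z\delta)$, for some $\delta\ne0$. In that case their two destination prefixes determine $z$.

Condition on the first destination prefix, and sum over the possible second prefixes in its cluster. Each term requires a specified value of $z$, and then the selection of that second prefix. The probability of different answers is thus at most
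$$\frac{\Lambda^72^{\Delta'_j+\mu}}{\theta}\cdot\Bigl(\frac{2^{-\mu}}{\theta}\Bigr)^2=O\bigl(\Lambda^72^{-6\nu}\bigr),$$
where we used $\Delta'_j,\zeta\le\nu$ and $\mu=10\nu$.

This also bounds the probability that $\alpha_j$ differs from its most frequent value given $\bar A_j$. Delete the pairs for which it does, for every $j$, and do the same for Bob.

The remaining set $S_3$ has at least $2^{\Lambda-\zeta'}$ pairs, where $\zeta'=\zeta+3$. Within it, $\bar A_j$ determines $\alpha_j$ and $\bar B_j$ determines $\alpha'_j$.

**Step 4 [The entropic solution].** Draw a uniform pair from $S_3$, take its transcript, and define
$$A_j=(\bar A_j,z'),\qquad B_j=(\bar B_j,z),\qquad C_j=(\bar C_j,z,z').$$
Property (P1) follows from Step 3.

Each full address has deficiency at most $\zeta'$. Hence any one of its segments has deficiency at most $\zeta'$ given any collection of its other segments. This proves (P2).

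The same observation gives
$$H(z\mid\bar C_j)\ge H(z\mid\bar B_j)\ge\mu-\zeta',\qquad H(z'\mid\bar C_j,z)\ge H(z'\mid\bar A_j)\ge\mu-\zeta'.$$
By Step 1, $H(\bar C_j)\ge\Lambda_j-\zeta'-7\log\Lambda$. Since $A_j$ has $\Lambda_j+\Delta_j+2\mu$ bits, we conclude that
$$H(A_j\mid C_j)=H(A_j)-H(C_j)\le\Delta_j+3\zeta'+7\log\Lambda.$$
The bound for $B_j$ is symmetric. This proves (P3) and completes the proof of Theorem 3.2. ∎

## 6 Hardness of NDP and EDP on Wall Graphs

The following observation is from [CKN18].

**Claim 6.1.** *Any $M$ edge-disjoint paths in a wall, each with at least one edge, include $M/9$ node-disjoint ones.*

*Proof.* All degrees are at most three. Thus a vertex lies on at most three of the paths, and is internal to at most one of them. Two paths can therefore meet only at an endpoint of one of them, and the endpoints of a path lie on at most four other paths.

Every subgraph of the intersection graph consequently has average degree at most eight. The intersection graph is thus 9-colorable, and we take its largest color class. ∎

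*Proof of Theorems 1.1 and 1.2.* Apply Theorem 1.3 with $\kappa=1$. With the resulting demand pairs, consider NDP in the grid, NDP in its wall, and EDP in its wall.

If $\varphi$ is satisfiable, all three optima are at least $R$. Otherwise all three are at most $9R/N^c$, by Claim 6.1 and the fact that the wall is a subgraph of the grid.

A polynomial-time $N^{c/2}$-approximation for any of the three problems would therefore decide 3SAT formulas with $n$ clauses in time $2^{O(n/\log n)}$. By the Sparsification Lemma [IPZ01], this contradicts ETH. ∎

## Appendix

## A Proof of Theorem 2.1

We use the quasi-linear assignment tester of Dinur [Din07, Section 8], which builds on [BS08]. It has a constant alphabet $\Sigma\supseteq\{0,1\}$ and a constant $\gamma_0>0$. In polynomial time, it turns a Boolean circuit of size $S$ into $S\,\mathrm{polylog}\,S$ constraints, each on two variables over $\Sigma$. The variables include the inputs of the circuit, and:

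- every accepted input extends to an assignment satisfying all constraints;
- every extension of an input at relative distance $\delta$ from the accepted inputs violates at least a $\gamma_0\delta$ fraction of the constraints.

A non-Boolean symbol at an input variable is read as $0$.

**Splitting the formula.** Let $g=\lceil\log^{\kappa'}n\rceil$, where the constant $\kappa'$ is chosen below, and let $w=\lceil3n/g\rceil$. Divide the variables into $g$ groups of size at most $w$. Classify the clauses by the ordered triple of groups they use, and divide each class into pieces of at most $w$ clauses. This gives $b\le g^3+g$ subformulas.

Describe each subformula, and each assignment to a group, by a string of one common length $\Theta(w\log n)$. Encode these strings by a systematic binary code with constant rate, constant relative distance $\delta_0$, and linear-size encoding circuits [Spi96].

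There is a single circuit of size $w\,\mathrm{polylog}\,n$ that takes four words, checks that they are codewords, and checks that the assignments encoded by the last three satisfy the subformula encoded by the first. The values of the literals are looked up using a sorting network.

Apply the tester to this circuit. It produces at most $w\log^{\kappa_0}n$ constraints, where $\kappa_0$ is an absolute constant. We choose $\kappa'=\kappa+\kappa_0+1$.

**The instance.** There is one vertex for each variable of the tester. Its block has one symbol for each of the $b$ subformulas. We create two families of edges, with all unspecified relations equal to $\Sigma^2$.

1. For each constraint of the tester, one edge imposes that constraint on all $b$ coordinates.
2. For each position of the code, we add ten edges, some of them loops. One checks that this position of the first word is correct for every subformula. The other nine correspond to ordered pairs among the last three words. They check that any two occurrences of the same group, in any subformulas, agree at this position.

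Replicate the smaller family uniformly, so that each family contains at least a third of the edges. The number of edges is between $\sqrt n$ and $O(n/\log^{\kappa+1}n)$. A satisfying assignment of $\varphi$ gives an assignment satisfying every edge.

**Soundness.** Suppose that an assignment violates at most a $\gamma'$ fraction of the edges. For every subformula, each of its four words is then within relative distance $12\gamma'/\gamma_0$ of the corresponding word of an accepted input. Words that are required to agree differ in at most a $30\gamma'$ fraction of their positions.

Choose $\gamma'$ so that $30\gamma'+24\gamma'/\gamma_0<\delta_0$. Then every decoded first word describes the correct subformula, and all decoded assignments to a given group coincide. Together these assignments satisfy $\varphi$.

Finally, replace each vertex by one copy per incident edge end, and join its copies by a constant-degree expander of equality constraints. This standard transformation changes the size and the gap by constant factors that do not depend on the alphabet [PY91; Din07, Section 4]. Equality of blocks is an allowed constraint. After omitting trivial equality loops, the graph is loopless and has bounded degree. ∎

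## B Auxiliary Lemmas

*Proof of Lemma 4.4.* It suffices to prove the lemma without $Z$ and then average. All norms below are taken under uniform probability measures.

For $f:\mathbb F^m\to\mathbb R_{\ge0}$, let $\mathsf Tf(\ell)$ be the average of $f$ on the line $\ell$. For a random line and $\theta\ne\theta'$, the points $\ell(\theta)$ and $\ell(\theta')$ are independent, and uniform subject to their first coordinates. Hence
$$\|\mathsf Tf\|_2^2\le\|f\|_1^2+\|f\|_2^2/q.$$

Define $p$ by $1/p=1/2+1/(2m)$. On a space of $q^m$ points we have $\|f\|_2\le\sqrt q\,\|f\|_p$, so $\|\mathsf T\|_{p\to2}\le\sqrt2$. Since $p\le2$, this bound tensorizes by Minkowski's inequality, giving $\|\mathsf T^{\otimes v}\|_{p\to2}\le2^{v/2}$.

Let $f$, $g$ and $\omega$ be the densities of $x$, $\ell$ and $(x,\ell)$. The last is taken with respect to the uniform distribution on incident pairs. By Jensen's inequality and Cauchy–Schwarz,
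$$\tfrac1p\operatorname{def}(x)+\tfrac12\operatorname{def}(\ell)-\operatorname{def}(x,\ell)=\mathbf E\log\frac{f(x)^{1/p}g(\ell)^{1/2}}{\omega(x,\ell)}\le\log\bigl\langle\mathsf T^{\otimes v}f^{1/p},g^{1/2}\bigr\rangle\le\frac v2.$$
We also have
$$\operatorname{def}(x,\ell)=\operatorname{def}(x)+\operatorname{def}(\sigma\mid x)=\operatorname{def}(\ell)+\operatorname{def}(t\mid\ell).$$
Substituting the average of these two expressions and multiplying by $2m$ proves the lemma. ∎

*Proof of Lemma 4.5.* Let $\mathcal L$ consist of all polynomials $P$ of degree at most $d$ for which $P(y)\in T(y)$ on at least a $\lambda^{-4}$ fraction of the points.

Distinct polynomials agree on at most a $d/q$ fraction of the points. If the list contained $M=\lfloor2\lambda^5\rfloor+1$ polynomials, inclusion–exclusion would give
$$\lambda\ge M\lambda^{-4}-M^2d/q\ge2\lambda-o(1),$$
which is impossible. This proves the bound on $|\mathcal L|$.

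Suppose that more than a $1/\lambda$ fraction of the tuples are not clean, and choose a witnessing polynomial $G$ for each of them.

With probability $1-O(1/q)$, a random line in $\mathbb F^{hm}$ has a nonconstant first coordinate in each of the $h$ factors. Its projections then form a uniformly random tuple $(\ell_1,\dots,\ell_h)$, and a random point on it is uniform in their product. If the tuple is not clean, assign to the line the restriction of its witness $G$. Assign zero to all other lines.

Choose $f(y)$ uniformly from $T'(y)$, and put $f(y)=y_1^{d+1}$ when $T'(y)$ is empty. The expected success probability of the test in Theorem 2.3 is at least $\lambda^{-3}/2$. Fix an $f$ attaining this value, and apply the theorem with $\epsilon_0=\lambda^{-4}>(d/q)^\tau$.

We obtain a polynomial $P$ of degree at most $d$ that agrees with $f$ on at least a $\lambda^{-3}/3$ fraction of the points. It agrees with $y_1^{d+1}$ on at most a $(d+1)/q$ fraction. Hence $P(y)\in T'(y)$ on at least a $\lambda^{-4}$ fraction of the points. This puts $P$ in $\mathcal L$, although the values of all members of $\mathcal L$ were removed from $T'$, a contradiction. ∎

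## References

- **[ACG+10]** M. Andrews, J. Chuzhoy, V. Guruswami, S. Khanna, K. Talwar, L. Zhang. Inapproximability of edge-disjoint paths and low congestion routing on undirected graphs. *Combinatorica* 30, 2010.
- **[AS03]** S. Arora, M. Sudan. Improved low-degree testing and its applications. *Combinatorica* 23, 2003.
- **[BKM25]** M. Bafna, Karthik C. S., D. Minzer. Near optimal constant inapproximability under ETH for fundamental problems in parameterized complexity. *STOC* 2025.
- **[BS08]** E. Ben-Sasson, M. Sudan. Short PCPs with polylog query complexity. *SIAM J. Comput.* 38, 2008.
- **[CDGT23]** J. Chuzhoy, M. Dalirrooyfard, V. Grinberg, Z. Tan. A new conjecture on hardness of low-degree 2-CSP's with implications to hardness of Densest $k$-Subgraph and other problems. *ITCS* 2023; arXiv:2211.05906.
- **[CFG+17]** M. Cygan, F. Fomin, A. Golovnev, A. Kulikov, I. Mihajlin, J. Pachocki, A. Socała. Tight lower bounds on graph embedding problems. *J. ACM* 64, 2017.
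- **[CK15]** J. Chuzhoy, D. H. K. Kim. On approximating node-disjoint paths in grids. *APPROX* 2015.
- **[CKN17]** J. Chuzhoy, D. H. K. Kim, R. Nimavat. New hardness results for routing on disjoint paths. *STOC* 2017.
- **[CKN18]** J. Chuzhoy, D. H. K. Kim, R. Nimavat. Almost polynomial hardness of node-disjoint paths in grids. *STOC* 2018; arXiv:1711.01980.
- **[CKS06]** C. Chekuri, S. Khanna, F. B. Shepherd. An $O(\sqrt n)$ approximation and integrality gap for disjoint paths and unsplittable flow. *Theory of Computing* 2, 2006.
- **[CL16]** J. Chuzhoy, S. Li. A polylogarithmic approximation algorithm for edge-disjoint paths with congestion 2. *J. ACM* 63, 2016.
- **[Din07]** I. Dinur. The PCP theorem by gap amplification. *J. ACM* 54, 2007.
- **[FKN02]** E. Friedgut, G. Kalai, A. Naor. Boolean functions whose Fourier transform is concentrated on the first two levels. *Adv. Appl. Math.* 29, 2002.
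- **[GKR+03]** V. Guruswami, S. Khanna, R. Rajaraman, F. B. Shepherd, M. Yannakakis. Near-optimal hardness results and approximation algorithms for edge-disjoint paths and related problems. *J. Comput. Syst. Sci.* 67, 2003.
- **[GLR+24]** V. Guruswami, B. Lin, X. Ren, Y. Sun, K. Wu. Parameterized inapproximability hypothesis under exponential time hypothesis. *STOC* 2024.
- **[HKSS24]** P. Harsha, M. Kumar, R. Saptharishi, M. Sudan. An improved line-point low-degree test. *FOCS* 2024; arXiv:2311.12752.
- **[IPZ01]** R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? *J. Comput. Syst. Sci.* 63, 2001.
- **[KS04]** S. Kolliopoulos, C. Stein. Approximating disjoint-path problems using packing integer programs. *Math. Program.* 99, 2004.
- **[Lub94]** A. Lubotzky. *Discrete Groups, Expanding Graphs and Invariant Measures.* Birkhäuser, 1994.
- **[Man17]** P. Manurangsi. Almost-polynomial ratio ETH-hardness of approximating densest $k$-subgraph. *STOC* 2017.
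- **[Mar86]** K. Marton. A simple proof of the blowing-up lemma. *IEEE Trans. Inform. Theory* 32, 1986.
- **[Mat14]** J. Matoušek. Near-optimal separators in string graphs. *Combin. Probab. Comput.* 23, 2014; arXiv:1302.6482.
- **[PY91]** C. Papadimitriou, M. Yannakakis. Optimization, approximation, and complexity classes. *J. Comput. Syst. Sci.* 43, 1991.
- **[RS95]** N. Robertson, P. Seymour. Graph minors XIII: The disjoint paths problem. *J. Combin. Theory Ser. B* 63, 1995.
- **[RT12]** P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. *SODA* 2012.
- **[Spi96]** D. Spielman. Linear-time encodable and decodable error-correcting codes. *IEEE Trans. Inform. Theory* 42, 1996.
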